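\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Isom}{\mathrm{Isom}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[The Smale conjecture in dimension at least five]{The Smale conjecture fails for all orientable manifolds and orbifolds of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

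\begin{abstract}
We prove that the diffeomorphism group of every closed orientable manifold or orbifold $\OO$ of dimension $d\geq 5$ has non-zero rational homotopy in degree $4k-d-2$ for all $k>3d/4$. Hence $\Diff_0(\OO)$ is not homotopy equivalent to a Lie group, and there is no metric for which $\Isom(\OO)\to\Diff(\OO)$ is a homotopy equivalence. For the proof we construct topological $\R^5$-bundles over spheres with non-zero Pontryagin classes of every degree. Such bundles were known in rank at least six.
\end{abstract}

\maketitle

\section{Introduction}

The isometries of a closed Riemannian manifold or orbifold $\OO$ form a compact Lie group $\Isom(\OO)$, while its diffeomorphisms form an infinite-dimensional group $\Diff(\OO)$. In low dimensions, and for a well chosen metric, the first group often carries the whole homotopy type of the second. The aim of this paper is to show that this never happens for an orientable $\OO$ of dimension at least five, whatever its topology and its metric.

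The \emph{Smale Conjecture}, proved by Hatcher \cite{hatcher}, says that $\Or(4)\to\Diff(S^3)$ is a homotopy equivalence. The same assertion about $\Isom(\OO)\to\Diff(\OO)$, for other geometric spaces $\OO$, is called the \emph{Generalized Smale Conjecture}. It was proved for hyperbolic $3$-manifolds by Gabai \cite{gabai}, and the case of spherical $3$-manifolds was completed by Bamler and Kleiner \cite{bamler-kleiner}. For orientable spherical $3$-orbifolds, Mecchia and Seppi \cite{mecchia-seppi} computed the isometry groups and proved the statement on $\pi_0$, and Chow and Li \cite{chow-li} later obtained the full conjecture.

In higher dimensions there are counterexamples in several families. Antonelli, Burghelea and Kahn \cite{abk} showed that the identity component $\Diff_0(M)$ does not have finite homotopy type for spheres of dimension at least $7$ and for certain other manifolds. Hyperbolic manifolds were treated by Farrell and Jones \cite{farrell-jones} and by Budney and Gabai \cite{budney-gabai}, and $S^4$ by Watanabe \cite{watanabe}. If $d$ is odd and large, the classes of Farrell and Hsiang \cite{farrell-hsiang} in the rational homotopy of $\Diff_\partial(D^d)$ survive in every $d$-manifold, as shown by Ebert \cite{ebert}. This concerns the finitely many degrees of the concordance stable range, and Ebert also shows that classes outside that range may die. To our knowledge, no result covering all orientable manifolds of dimension at least five was available. We prove:

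\begin{Theorem*}[Failure of the Generalized Smale Conjecture in dimension at least five]
Let $\OO$ be a closed orientable manifold or orbifold of dimension $d\geq 5$. Then
$$\pi_{4k-d-2}\,\Diff(\OO)\otimes\Q\neq 0\qquad\text{for every integer } k>3d/4\,.$$
In particular $\Diff_0(\OO)$ is not weakly equivalent to a Lie group, nor to any finite-dimensional complex.
\end{Theorem*}

The classes are supported in a disc, so they become trivial in the homeomorphism group. We draw two further consequences. First, $B\Diff_\partial(M)$ is never equivalent to a finite-dimensional complex when $M$ is a compact orientable manifold of dimension at least five (Corollary \ref{cor classifying}). For connected orientable $3$-manifolds with non-empty boundary it is always equivalent to a finite one, as conjectured by Kontsevich and proved in \cite{bbs}. Second, using Watanabe's theorem in dimension four, the Generalized Smale Conjecture fails for \emph{every} orientable spherical orbifold of dimension greater than three (Corollary \ref{cor spherical}).

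The proof starts from a discovery of Weiss \cite{weiss}: the rational Pontryagin class $p_k$ of a topological $\R^d$-bundle can be non-zero for $k>d/2$, which is impossible for a vector bundle. The resulting classes in the homotopy of $\Diff_\partial(D^d)$ were studied in \cite{kupers-rw,krannich-rw}, and were applied to hyperbolic manifolds in \cite{bfj}. Galatius and Randal-Williams \cite{grw} proved that all $p_k$ are non-zero in the cohomology of $B\Top(d)$ for $d\geq4$. What we need is that they are non-zero on bundles over \emph{spheres}. Krannich and Kupers \cite{krannich-kupers} proved this for $d\geq6$. We prove it for $d=5$, and hence for all $d\geq5$.

\begin{Theorem*}[Pontryagin classes in rank five]
For every $k\geq1$ there is a topological $\R^5$-bundle over $S^{4k}$ with $p_k\neq0$.
\end{Theorem*}

Our construction is independent of the works just cited, and it uses neither embedding calculus nor moduli spaces of manifolds. We find families of embedded circles in $\R^5$ whose Euler class has a prescribed non-zero power. We then replace a neighbourhood of each circle by a mapping torus of the monodromy of the $E_8$ singularity. The ambient $5$-manifold keeps its homeomorphism type, but the family acquires a signature defect. The idea of extracting Pontryagin classes from the signature defects of periodic maps is already present in \cite{grw}.

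To show that the resulting families of diffeomorphisms of $D^d$ survive in $\OO$, we argue in the manner of Milnor's detection of exotic spheres \cite{milnor-spheres}. A null-homotopy in $\Diff(\OO)$ would produce a closed $4k$-orbifold with $p_k\neq0$. For $k>3d/4$ its cohomology has a gap which forces the signature, and every other term of the signature formula, to vanish.

\subsection*{Organization of the paper} Section \ref{sec background} collects the classical results on orbifolds and topological bundles that we use. In Section \ref{sec rank five} we construct the bundles of rank five. In Section \ref{sec smale} we prove the main theorem and its corollaries, and we discuss the cases which remain open.

\section{Orbifolds and topological bundles}\label{sec background}

Homology has rational coefficients unless otherwise stated. We write $\varepsilon^r$ for a trivial bundle of rank $r$, and \emph{framed} means stably framed. Hirzebruch's polynomial $L_k$ is the sum of $s_kp_k$ and of decomposable terms, where $s_k\neq0$.

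\subsection{Orbifolds and their signature}\label{subsec orbifolds}

Orbifolds are smooth and effective, and manifolds are a special case. A diffeomorphism is a homeomorphism of the underlying spaces which lifts to diffeomorphisms in charts, and $\Diff(\OO)$ has the $C^\infty$ topology. Two nearby diffeomorphisms of a closed orbifold differ by the exponential of a unique small vector field \cite{schmeding}. Therefore continuous families of diffeomorphisms can be approximated by smooth families, also in the relative sense. The groups $\Diff_\partial(M)$ and $\Homeo_\partial(M)$ consist of maps which are the identity near $\partial M$.

The \emph{inertia orbifold} of an orbifold $E$ consists of the pairs formed by a point and a conjugacy class in its local group. The trivial classes give a copy of $E$, and the other components are the \emph{twisted sectors}. The normal bundle of a twisted sector splits according to the eigenvalues of the group element. Kawasaki's signature theorem \cite{kawasaki} states that, if $E$ is closed and oriented of dimension $4k$, then
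\begin{equation}\label{eq kawasaki}
\sign(E)=\langle L_k(TE),[E]\rangle+\sum_S\langle \mathcal L_S,[S]\rangle\,.
\end{equation}
The sum runs over the twisted sectors, and $\mathcal L_S$ is a constant multiple of the class which appears in the $G$-signature theorem \cite[Theorem 6.12]{atiyah-singer}. We only need to know that $\mathcal L_S$ is a polynomial in the Pontryagin classes of $TS$ and in the Chern, Pontryagin and Euler classes of the summands of the normal bundle. The Euler class and $[S]$ may have coefficients in the orientation system of $S$.

\subsection{Topological bundles}\label{subsec topological}

Let $\Top(d)$ be the group of homeomorphisms of $\R^d$ fixing the origin, and let $\Top$ be the union of these groups. By \cite{kister} we need not distinguish between $\R^d$-bundles and microbundles of rank $d$. We will use the following facts.

\begin{enumerate}
\item[(T1)] The map $B\Or\to B\Top$ is a rational equivalence. Thus topological bundles have rational Pontryagin classes, and a stable bundle over $S^{4k}$ has infinite order if and only if $p_k\neq0$. The signature theorem holds for closed oriented topological manifolds. See \cite{kirby-siebenmann}.

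\item[(T2)] If $p:E\to P$ is a bundle of topological manifolds over a smooth manifold, then $TE\cong T_vE\oplus p^*TP$, where $T_vE$ is the vertical tangent microbundle. A splitting compatible with the inclusion of $T_vE$ and with the projection to $p^*TP$ is unique up to homotopy. Indeed two of them differ by a map $(v,a)\mapsto(f_a(v),a)$ with $f_0=\mathrm{id}$, and one can replace $f_a$ by $f_{ta}$.

\item[(T3)] The product of $\R$ with the open cone on a homology $3$-sphere is a topological manifold. This is the double suspension theorem of Cannon and Edwards \cite{cannon}.

\item[(T4)] A compact contractible topological $5$-manifold with boundary $S^4$ is a disc, by the topological Poincar\'e theorem \cite{newman} and the generalized Schoenflies theorem. The group of homeomorphisms of a disc fixing the boundary is contractible, by the Alexander trick.

\item[(T5)] The \emph{topological derivative} of a homeomorphism $f$ of $\R^d$ at $v$ is the germ $\tau f(v)$ of $w\mapsto f(v+w)-f(v)$ at the origin. The simplicial group of such germs is equivalent to $\Top(d)$, and the subgroup of smooth germs to $\Or(d)$. Morlet's theorem says that, for $d\geq5$ and $n\geq2$, the derivative induces an isomorphism
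$$\pi_n\big(\Homeo_\partial(D^d),\Diff_\partial(D^d)\big)\cong\pi_{n+d}\big(\Top(d),\Or(d)\big)\,.$$
See \cite{burghelea-lashof} and \cite[Essay V, Theorem 3.4]{kirby-siebenmann}.
\end{enumerate}

We also use Serre's theorem that framed bordism tensored with $\Q$ is rational homology.

\section{Pontryagin classes in rank five}\label{sec rank five}

This section is devoted to the following result.

\begin{Theorem}[Pontryagin classes in rank five]\label{thm rank five}
For every $k\geq1$ there is a topological $\R^5$-bundle over $S^{4k}$ with $p_k\neq0$. Consequently $B\Top(d)\to B\Top$ is surjective on rational homotopy groups for all $d\geq5$.
\end{Theorem}

For $k=1,2$ there are vector bundles of rank five with this property. From now on we fix $k\geq3$ and put
$$N=2k-3\,,\qquad m=5N\,.$$

\subsection{Families of circles in $\R^5$}

\begin{Lemma}\label{lemma circles}
Let $\Lambda\to\CP^m$ be a smooth principal circle bundle with Euler class $y\neq0$. There exist a closed framed $2N$-manifold $B$, a smooth map $B\to\CP^m$, and a smooth map $\gamma:T\to\R^5$ defined on the induced circle bundle $T\to B$, such that:
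\begin{enumerate}
\item $\langle y^N,[B]\rangle\neq0$;
\item $\gamma$ embeds every fibre of $T$;
\item the derivative $\gamma'$ along the fibres never lies on the first coordinate axis.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $J=4N$. For $b\in\CP^m$ let $P_b$ be the space of real trigonometric polynomials on the circle $\Lambda_b$ which have degree at most $J$ and mean zero. These spaces form a real vector bundle $P$ of rank $2J$. It is the sum of the first $J$ tensor powers of the complex line bundle associated with $\Lambda$, so its Euler class is $\pm J!\,y^J$.

Call distinct points $t_1,\dots,t_j\in\Lambda_b$ with weights $\lambda_i>0$ \emph{balanced} if $\sum\lambda_if(t_i)$ is the mean of $f$ for every trigonometric polynomial $f$ of degree at most $J$. Then $j>J$, since otherwise $\prod_i(1-\cos(t-t_i))$ would violate the condition. The $2J+1$ equations on the variables $t_i,\lambda_i$ have independent differentials. Indeed, a relation among them is a polynomial of degree at most $J$ with a double zero at each $t_i$, and such a polynomial vanishes. So the balanced $j$-tuples in the fibres of $\Lambda$ form a manifold of dimension
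$$2m+2j-2J-1=2N+2j-1\,.$$

Given a smooth map $\gamma:\Lambda\to\R^5$, call $t\in\Lambda$ \emph{bad} if $\gamma'(t)$ lies on the first axis, or if $\gamma(t)=\gamma(t')$ for another point $t'$ of the same fibre. The bad set is closed, because $\gamma'=0$ at a point where such pairs collide. We claim that $\gamma$ can be chosen so that no balanced tuple with $j\leq2J+1$ consists of bad points.

Suppose that such a tuple exists. For each $t_i$ at which $\gamma'$ is not on the axis, choose a partner $t_i'$. The points $t_i$ and their partners form a set of $l$ points, with $4N<j\leq l\leq4J+2$. Partition this set according to the value of $\gamma$. A class of size $r\geq2$ imposes $5(r-1)\geq5r/2$ linear equations on $\gamma$. A class of size one is a point where $\gamma'$ lies on the axis, and imposes $4$ equations. In total there are at least $5l/2$ equations. On the other hand, the configurations of a given combinatorial type form a manifold of dimension
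$$(2N+2j-1)+(l-j)\leq 2N+2l-1<5l/2\,.$$
Embed $\Lambda$ in a Euclidean space, and let $\gamma$ vary in a finite-dimensional space of polynomial maps which realizes arbitrary $1$-jets at any $4J+2$ points. The equations are then independent. The maps $\gamma$ to be avoided therefore lie in the images of finitely many manifolds of smaller dimension, and the claim follows from Sard's theorem.

Fix such a $\gamma$. Evaluation at the bad points of $\Lambda_b$ defines a compact subset of the dual of $P_b$. By the claim and Carath\'eodory's theorem, its convex hull does not contain $0$. Hence some element of $P_b$ is positive at all bad points of $\Lambda_b$. This condition is convex, and it persists in nearby fibres because the bad set is closed. A partition of unity gives a smooth section $f$ of $P$ which is positive on the whole bad set, and we may take $f$ transverse to the zero section.

If $f_b=0$, then $\Lambda_b$ has no bad point. The zero set $B_0$ of $f$ is a closed oriented $2N$-manifold with
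$$\langle y^N,[B_0]\rangle=\pm J!\,\langle y^m,[\CP^m]\rangle\neq0\,.$$
Finally, take a framed manifold $B\to B_0$ which represents a non-zero multiple of $[B_0]$.
\end{proof}

\subsection{A fibre sum with the $E_8$ singularity}

Let $F_0$ be the intersection of the surface $z_1^2+z_2^3+z_3^5=1$ with a large closed ball in $\C^3$, and let
$$g(z_1,z_2,z_3)=(-z_1,\,e^{2\pi i/3}z_2,\,e^{2\pi i/5}z_3)\,.$$
We recall the classical description of this Milnor fibre and of its monodromy (see \cite{milnor-singular}). The $4$-manifold $F_0$ is homotopy equivalent to a wedge of eight $2$-spheres, its boundary is the Poincar\'e homology sphere, and its intersection form is the negative definite $E_8$ form. The map $g$ has order $30$, and its characteristic polynomial on $H_2(F_0;\Z)$ is the $30$th cyclotomic polynomial. This polynomial takes the value $1$ at $1$, so $g-1$ is invertible on $H_2(F_0;\Z)$.

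Let $F$ be the union of $F_0$ with the cone on its boundary, and extend $g$ over the cone. The space $F$ is a simply connected homology manifold. It is smooth except at the cone point, and $F\times\R$ is a topological manifold by (T3).

\begin{Lemma}\label{lemma section}
There is a multiple $q$ of $30$ with the following property. Let $\Lambda=S^{2m+1}/\Z_q$, where $\Z_q$ acts by scalars, and let a generator of $\Z_q$ act on $F_0$ as $g$. Then the bundle $S^{2m+1}\times_{\Z_q}\Int F_0\to\Lambda$ has a smooth section with trivial normal bundle.
\end{Lemma}

\begin{proof}
We first check that, for every $\Z_a$-module $A$, the inflation $H^j(\Z_a;A)\to H^j(\Z_{a^2};A)$ vanishes for $j\geq3$. Let $t$ be a generator and $\nu=1+t+\dots+t^{a-1}$. Comparing the periodic resolutions, one sees that in degrees $2i$ and $2i+1$ the inflation is multiplication by $a^i$, viewed respectively as a map
$$\ker(t-1)/\nu A\to\ker(t-1)/a\nu A\,,\qquad \ker\nu/(t-1)A\to\ker(a\nu)/(t-1)A\,.$$
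It vanishes for $j\geq3$ because $a\ker(t-1)\subset\nu A$ and $a\ker\nu\subset(t-1)A$.

Let $W$ be the universal cover of the oriented frame bundle of $\Int F_0$. The covering has degree at most two, so $dg$ lifts to an action of $\Z_{60}$ on $W$. Consider the fibrewise Postnikov tower of the associated bundle over $B\Z_{60}$. Its first stage has a section, since $W$ is simply connected. Suppose that the $i$th stage has a section after pulling back to $B\Z_a$. The obstruction to lifting it to the next stage lies in $H^{i+2}(\Z_a;\pi_{i+1}W)$, and it vanishes over $B\Z_{a^2}$. After finitely many steps we obtain a section of the $(2m+1)$st stage over some $B\Z_q$. Over the $(2m+1)$-manifold $\Lambda$ it lifts to a section of the bundle with fibre $W$. This gives the required section together with a normal frame.
\end{proof}

Fix $q$ and $\Lambda$ as in Lemma \ref{lemma section}. Removing an open tubular neighbourhood of the section from $S^{2m+1}\times_{\Z_q}F$, we obtain a bundle
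$$Y\to\Lambda$$
whose fibre $F^\circ$ is the complement of an open disc in $F$. We identify a collar of $\partial Y$ with a collar of $\Lambda\times S^3$ in $\Lambda\times D^4$, preserving fibres and orientations. This identification extends to a map $Y\to\Lambda\times D^4$ over $\Lambda$. We also choose a connection on $Y$ which is smooth away from the cone points, is the given flat connection near them, and is trivial on the collar.

The fibres of $Y\times\R\to\Lambda$ are topological $5$-manifolds. Let $\zeta$ be the restriction of their tangent microbundle to $Y\times\{0\}$. Over the collar it is trivialized by the coordinate field of $\R$, followed by the coordinate fields $\partial_1,\dots,\partial_4$ of $D^4$. Thus $\zeta$ descends to an $\R^5$-bundle over
$$\Theta=Y/\partial Y\,,$$
trivialized at the base point.

The space $\Theta$ is simply connected, because $F^\circ$ is. The homology of $\Lambda$ with coefficients in $H_2(F)$ vanishes, because $g$ has no invariant vectors in $H_2(F)$. So the reduced rational homology of $\Theta$ is $\Q$ in degrees $4$ and $2m+5$, and zero otherwise. In degrees up to $2m+3$ the rational homotopy groups of $\Theta$ are therefore those of $S^4$. As $k\geq3$, we get
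\begin{equation}\label{eq theta}
\pi_{4k-1}(\Theta)\otimes\Q=0\,,\qquad H_{4k}(\Theta)=0\,.
\end{equation}

A \emph{marking} of a compact smooth manifold $\Omega$ of dimension at least six consists of a neat submanifold $U$ of codimension four, a tubular neighbourhood $U\times D^4$, and a smooth map $u:U\to\Lambda$. All data are taken to be products near the boundary. The \emph{fibre sum} along the marking is
$$\Omega^\sharp=(\Omega\setminus U\times\Int D^4)\cup u^*Y\,.$$
It is a topological manifold by (T3). It comes with two maps
$$\varphi:\Omega^\sharp\to\Omega\,,\qquad c:\Omega^\sharp\to\Theta\,.$$
On $u^*Y$ they are induced by $Y\to\Lambda\times D^4$ and by $Y\to\Theta$. Elsewhere $\varphi$ is the identity and $c$ is constant.

Now apply Lemma \ref{lemma circles} to the circle bundle $\Lambda\to\CP^m$. Let $D^5$ be a round disc in the torus $\TT^5=\R^5/\Z^5$. After rescaling, $\gamma$ embeds $T$ in $B\times\Int D^5$ over $B$. Rotate the standard frame of $\R^5$, in the plane spanned by the first basis vector and $\gamma'$, through the smaller angle which makes the first vector point along $\gamma'$. This is well defined by (3), and it gives a frame along $T$ which is homotopic to the constant one. We therefore obtain a fibrewise tubular neighbourhood $T\times D^4\subset B\times\Int D^5$, and a frame $e_1,\dots,e_5$ of the vertical tangent bundle of $B\times\TT^5\to B$, such that
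\begin{equation}\label{eq frame}
(e_1,\dots,e_5)=(\partial_\theta,\partial_1,\dots,\partial_4)\qquad\text{on }T\times D^4\,.
\end{equation}
Here $\partial_\theta$ generates the circle action on $T$. Together with the bundle map $T\to\Lambda$, this neighbourhood is a marking of $B\times\TT^5$.

\begin{Lemma}\label{lemma trivial bundle}
There is a homeomorphism $h:(B\times\TT^5)^\sharp\to B\times\TT^5$ over $B$ which is the identity on a neighbourhood of $B\times(\TT^5\setminus\Int D^5)$.
\end{Lemma}

\begin{proof}
By isotopy extension, $(B\times D^5)^\sharp\to B$ is a fibre bundle, trivialized near the boundary. Its fibre is obtained from $D^5$ by replacing a copy of $S^1\times D^4$ with a mapping torus of $F^\circ$. The monodromy acts on $H_2(F^\circ;\Z)$ as a generator of the group generated by $g$, so its characteristic polynomial is the same as that of $g$. By the Wang sequence, the map from the mapping torus to $S^1\times D^4$ is an isomorphism on integral homology. It is also an isomorphism on fundamental groups. By the theorems of Mayer--Vietoris and van Kampen the fibre is contractible. The conclusion follows from (T4), applied to a slightly smaller disc.
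\end{proof}

\subsection{A closed manifold and its signature}

Frame $B\times\TT^5$ by $e_1,\dots,e_5$ and the framing of $B$. This framed and marked manifold has dimension $2N+5=4k-1$. It defines an element of the framed bordism group of the Thom space of $\Lambda\times\R^4$. The group is torsion, since $H_{4k-5}(\Lambda)=0$. After replacing $B$ by several disjoint copies of itself, we may thus assume that $B\times\TT^5$ bounds a framed and marked $4k$-manifold $\Omega$. Let $U$ be its marking, so that $\partial U=T$. Let $\Omega'$ be a copy of $\Omega$ with the opposite framing, and put
$$X_0=\Omega\cup\Omega'\,,\qquad X=\Omega^\sharp\cup_h\Omega'\,.$$
The first is a closed framed smooth manifold, and the second is a closed oriented topological manifold.

\begin{Lemma}\label{lemma signature}
The signature of $X$ is non-zero.
\end{Lemma}

\begin{proof}
We have $\sign X_0=0$, so Novikov additivity gives $\sign X=\sign\Omega^\sharp-\sign\Omega$. Since $\varphi$ is a map of pairs of degree one, this difference is the signature of the intersection form on the kernel $K$ of $\varphi_*:H_{2k}(\Omega^\sharp)\to H_{2k}(\Omega)$.

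Both $\varphi$ and its restriction $u^*Y\to U\times D^4$ are surjective on homology, and their mapping cones have the same homology by excision. Hence inclusion identifies $K$ with the kernel of $H_{2k}(u^*Y)\to H_{2k}(U)$. The bundle $u^*Y$ has a section, so this kernel is $H_{2k-2}(U;H_2(F))$.

For $a\mid30$ let $U_a\to U$ be the $a$-fold cyclic covering induced by $u$. Then $u^*Y$ is a submanifold of codimension zero in $Z=U_{30}\times_{\Z_{30}}F$, and $H_{2k}(Z)$ is the invariant part of
$$H_{2k}(U_{30})\ \oplus\ \big(H_{2k-2}(U_{30})\otimes H_2(F)\big)\ \oplus\ \big(H_{2k-4}(U_{30})\otimes H_4(F)\big)\,.$$
The image of $K$ lies in the sum of the last two summands. By naturality of the Serre spectral sequence, $K$ projects isomorphically onto the invariant part of the middle one. The last summand is orthogonal to itself and to the middle one. Now $H_2(F;\C)$ is negative definite, and it is the sum of the faithful characters of $\Z_{30}$, each taken once. If $\sigma_\chi$ denotes the signature of the $\chi$-eigenspace of $H_{2k-2}(U_{30};\C)$, it follows that $\sign K=-\sum\sigma_\chi$, where $\chi$ runs over the faithful characters. Since $\sign U_a=\sum_{\chi^a=1}\sigma_\chi$, M\"obius inversion gives
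\begin{equation}\label{eq moebius}
\sign X=-\sum_{a\mid30}\mu(30/a)\,\sign U_a\,.
\end{equation}

The boundary of $U_a$ is a circle bundle over $B$ with rational Euler class $y/a$. Glue its disc bundle $D_a$ to $U_a$, obtaining a closed oriented manifold $\widehat U_a$ of dimension $4k-4$. The signature of $D_a$ is that of the form $\pm\langle\alpha\beta\,y/a,[B]\rangle$ on $H^{N-1}(B)$, so it does not depend on $a$. Here and below the signs $\pm$ are independent of $a$.

The framing of $\Omega$ and the normal frame of $U$ induce a framing of $U$, and hence of $U_a$. By \eqref{eq frame}, along the boundary it consists of the framing of $B$, the direction of the circles and the direction of the collar. The last two form the tautological trivialization of the vertical tangent bundle of $D_a$ over $\partial D_a$. Therefore $T\widehat U_a$ is stably isomorphic to a complex line bundle whose Chern class is, up to sign, the Thom class of $D_a$. Let $b\neq0$ be the coefficient of $z^{2k-2}=z^{N+1}$ in $z/\tanh z$. The signature theorem for $\widehat U_a$ reads
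$$\sign U_a+\sign D_a=\pm\,b\,a^{-N}\langle y^N,[B]\rangle\,.$$
We substitute this in \eqref{eq moebius}. The terms $\sign D_a$ cancel because $\sum_{a\mid30}\mu(30/a)=0$, and we find
$$\sign X=\pm\,b\,\frac{(2^N-1)(3^N-1)(5^N-1)}{30^N}\,\langle y^N,[B]\rangle\,,$$
which is non-zero.
\end{proof}

\subsection{The tangent bundle}

It remains to reduce the tangent bundle of $X$ to rank five, and to pass from $X$ to a sphere.

\begin{Lemma}\label{lemma tangent}
The tangent microbundle of $X$ is stably isomorphic to an $\R^5$-bundle $\xi$, obtained by gluing $c^*\zeta$ over $\Omega^\sharp$ to $\varepsilon^5$ over $\Omega'$. Over $B\times(\TT^5\setminus\Int D^5)$, where $c$ is constant, the gluing map is the identity.
\end{Lemma}

\begin{proof}
Represent the framing of $X_0$ by a frame $e_1,\dots,e_{4k+s}$ of $X_0\times\R^s$, with $s\geq2$. A bicollar of $B\times\TT^5\times\R^s$ fibres over $B'=B\times(-1,1)\times\R^s$. On this bicollar we may assume that $e_1,\dots,e_5$ are the vertical fields chosen above, and that the other fields are lifts of a frame of $B'$.

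Put $U'=U\times\R^s$. The field $\partial_\theta$, defined near $\partial U'$, extends to a nowhere zero field $w$ on $U'$. By \eqref{eq frame}, the $5$-frames $(e_1,\dots,e_5)$ and $(w,\partial_1,\dots,\partial_4)$ on $U'\times D^4$ agree near $\partial U'\times D^4$. The Stiefel manifold of $5$-frames in $\R^{4k+s}$ is $(4k+s-6)$-connected, and $\dim U=4k-4$. Hence, after a homotopy of the framing which is fixed near $B\times\TT^5\times\R^s$, they agree on all of $U'\times D^4$. Let $\nu$ be the quotient of $T(X_0\times\R^s)$ by the span of $e_1,\dots,e_5$. It is trivialized by the remaining fields, and over $U'\times D^4$ it is pulled back from $TU'/\R w$.

Choose a Riemannian metric on $U'$ for which, near the boundary, the projection to $B'$ is a Riemannian submersion. Let $p$ be a point of $u^*Y\times\R^s$ lying over $x\in U'$. Given a point $p'$ near $p$ in the same fibre, a small $t\in\R$ and a small vector $a\perp w(x)$, transport $p'$ by the connection, first along the geodesic with initial velocity $a$ and then along the flow of $w$ for time $t$. This gives a chart around $p$ which depends continuously on $p$. The pairs $(p',t)$ form the fibre of $\zeta$, so these charts identify the tangent microbundle of $u^*Y\times\R^s$ with $c^*\zeta\oplus\varphi^*\nu$. Near $U'\times S^3$ the charts are smooth, and they induce the linear splitting whose first summand has the frame $e_1,\dots,e_5$. Extending this linear splitting over the smooth part, we obtain
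$$T(\Omega^\sharp\times\R^s)\cong c^*\zeta\oplus\varphi^*\nu\,,\qquad T(\Omega'\times\R^s)\cong\varepsilon^5\oplus\nu\,.$$

Near the boundary $w=\partial_\theta$. There, in both formulas, the first summand is the vertical tangent microbundle of the projection to $B'$, and the second is the pull-back of $TB'$ with its chosen frame. Since $h$ is a homeomorphism over $B$, it respects these splittings up to homotopy by (T2), and it respects the trivializations of the second summands. Thus $TX$ is stably isomorphic to the bundle obtained by gluing the first summands by the vertical derivative of $h$. The last assertion follows from Lemma \ref{lemma trivial bundle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rank five}]
Let $\Sigma=(B\times D^5)/(B\times\partial D^5)$, regarded as a quotient of $B\times\TT^5$. The map $c\circ h^{-1}$ induces a map $\bar c:\Sigma\to\Theta$, and the gluing map of Lemma \ref{lemma tangent} is a trivialization of $\bar c^{\,*}\zeta$. Hence $\zeta$ extends to an $\R^5$-bundle $\bar\zeta$ over the mapping cone $C$ of $\bar c$. Define $r:X\to C$ to be $c$ on $\Omega^\sharp$, to send a collar of $\partial\Omega'$ onto the cone on $\Sigma$, and to send the rest of $\Omega'$ to the vertex. Then $r^*\bar\zeta\cong\xi$. By (T1) and Lemma \ref{lemma signature},
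$$\langle L_k(\bar\zeta),r_*[X]\rangle=\sign X\neq0\,.$$

We claim that $H_{4k}(C)$ is spanned by spherical classes. By \eqref{eq theta} the boundary map $H_{4k}(C)\to H_{4k-1}(\Sigma)$ is injective. Since $\Sigma$ is a simply connected suspension, $H_{4k-1}(\Sigma)$ is spanned by maps $S^{4k-1}\to\Sigma$. Again by \eqref{eq theta}, a non-zero multiple of each such map becomes null-homotopic in $\Theta$. The null-homotopy and the cone form a map $S^{4k}\to C$ whose boundary is that multiple. This proves the claim.

So $L_k(\bar\zeta)$ is non-zero on some map $S^{4k}\to C$. On a sphere $L_k=s_kp_k$, and the pull-back of $\bar\zeta$ is the required bundle. The statement for $d\geq5$ follows by adding a trivial bundle.
\end{proof}

\section{Generalized Smale conjecture in higher dimensions}\label{sec smale}

We can now prove the main theorem, in the following more precise form.

\begin{Theorem}[Failure of the Generalized Smale Conjecture in dimension at least five]\label{thm main}
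Let $\OO$ be a closed orientable orbifold of dimension $d\geq5$, and let $D^d$ be a disc embedded in its regular part. For every integer $k>3d/4$, the image of the homomorphism
$$\pi_{4k-d-2}\,\Diff_\partial(D^d)\longrightarrow\pi_{4k-d-2}\,\Diff(\OO)$$
induced by extension by the identity contains an element of infinite order. In particular $\Diff_0(\OO)$ is not weakly equivalent to a finite-dimensional complex, and $\Isom(\OO)\to\Diff(\OO)$ is not a weak equivalence for any Riemannian metric on $\OO$.
\end{Theorem}

Throughout the proof we write $n=4k-d-1$. The hypothesis on $k$ means that
$$n\geq2d\,.$$

\subsection{Families of diffeomorphisms of the disc}

We first translate Theorem \ref{thm rank five} into a statement about smooth maps.

\begin{Lemma}\label{lemma disc}
There is a class in $\pi_{n-1}\Diff_\partial(D^d)$ each of whose non-zero multiples has a smooth representative $(f_s)_{s\in S^{n-1}}$ for which there exist:
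\begin{enumerate}
\item a diffeomorphism $\Psi$ of $D^n\times D^d$, equal to the identity near $D^n\times\partial D^d$ and to $(rs,v)\mapsto(rs,f_s(v))$ near $S^{n-1}\times D^d$;
\item a map $\psi:D^n\times D^d\to\GL_d(\R)$, equal on the boundary to the derivative of $\Psi$ along $D^d$;
\end{enumerate}
such that the class $\beta\in\pi_{4k-1}(\Or)$ of the map $(1_n\oplus\psi)^{-1}d\Psi$ has infinite order.
\end{Lemma}

On the boundary of the $(4k-1)$-ball $D^n\times D^d$, the last map takes values in the contractible group of block triangular matrices with identity diagonal blocks. Thus $\beta$ is well defined.

\begin{proof}
By Theorem \ref{thm rank five} there is $\alpha\in\pi_{4k-1}\Top(d)$ of infinite order in $\pi_{4k-1}\Top$. By (T5) the image of $\alpha$ in $\pi_{4k-1}(\Top(d),\Or(d))$ is the derivative $\tau A$ of a family $(A_s)_{s\in D^n}$ in $\Homeo_\partial(D^d)$. We may take this family smooth and radially constant near $S^{n-1}$. Let $(f_s)$ be its restriction to $S^{n-1}$. Since the relative class comes from $\alpha$, the boundary values of $\tau A$ extend to a map $\psi$ into the smooth germs such that $\psi^{-1}\tau A$ represents $\alpha$. We identify smooth germs with their linear parts by the usual deformation. This gives (2).

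The family $(f_s)$ defines an element of $\pi_0\Diff_\partial(D^{n-1}\times D^d)$, which depends additively on $\alpha$. This group is the group of homotopy $(4k-1)$-spheres \cite{cerf}, which is finite \cite{kervaire-milnor}. Replace $\alpha$ by a multiple for which the element vanishes. An isotopy to the identity, placed in a collar of $S^{n-1}$ in $D^n$, then gives $\Psi$ as in (1).

The homeomorphism $\widehat A(s,v)=(s,A_s(v))$ agrees with $\Psi$ near the boundary of the ball. By the Alexander trick they are isotopic relative to a neighbourhood of the boundary, so $\tau\Psi$ and $\tau\widehat A$ are homotopic relative to the boundary. Next, the germs
$$(\sigma,w)\longmapsto\big(\sigma,\,A_{s+t\sigma}(v+w)-A_s(v)\big)\,,\qquad t\in[0,1]\,,$$
deform $\tau\widehat A$ to $1_n\oplus\tau A$. On the boundary they are smooth, and the deformation only rescales the off-diagonal block of their linear part. Hence $\beta$ and $\alpha$ have the same image in $\pi_{4k-1}\Top$, and $\beta$ has infinite order. The same argument applies to every non-zero multiple of $\alpha$.
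\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm main}]
Suppose that a non-zero multiple of the class of Lemma \ref{lemma disc} becomes trivial in $\Diff(\OO)$, and let $f_s$, $\Psi$, $\psi$ and $\beta$ be the corresponding data. Write $S^n=D^n_+\cup D^n_-$. Then $(f_s)$ extends to a smooth family $(f_s)_{s\in D^n_-}$ of diffeomorphisms of $\OO$, radially constant near the boundary. Define a diffeomorphism $\Phi$ of $S^n\times\OO$ as follows. It is $(s,v)\mapsto(s,f_s(v))$ on $D^n_-\times\OO$, it is $\Psi$ on the ball $\Delta=D^n_+\times D^d$, and it is the identity elsewhere. Outside $\Delta$ it preserves the projection to $S^n$. Let
$$E=(D^{n+1}\times\OO)\cup_\Phi(D^{n+1}\times\OO)\,.$$
This is a closed orientable orbifold of dimension $4k$. We compute each term of \eqref{eq kawasaki}.

\medskip

\textit{Step 1: a gap in the cohomology.} Let $S$ be a component of $E$ or a twisted sector of $E$. Then $S$ is the union of $D^{n+1}\times S_1$ and $D^{n+1}\times S_2$ along their boundaries, where $S_1$ and $S_2$ are components of the inertia orbifold of $\OO$. Take cohomology with coefficients in any flat real line bundle on $S$. Then $H^i(D^{n+1}\times S_1)=0$ for $i>d$, while
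$$H^i(S,D^{n+1}\times S_1)\cong H^{i-n-1}(S_2)=0\qquad\text{for } i\leq n\,.$$
Therefore
\begin{equation}\label{eq gap}
H^i(S)=0\qquad\text{for } d<i\leq n\,.
\end{equation}
Since $d<2k\leq n$, it follows that $\sign(E)=0$.

Moreover, \emph{a product of classes of degree at most $2d$ on $S$ vanishes if its total degree exceeds $d$.} Indeed, either some factor has degree in the interval $(d,2d]$, or all factors have degree at most $d$ and some partial product has degree in that interval. As $2d\leq n$, in both cases \eqref{eq gap} applies. The Chern, Pontryagin and Euler classes of a bundle of real rank at most $d$ have degree at most $2d$, so this covers all products of such classes.

\medskip

\textit{Step 2: the twisted sectors.} A twisted sector $S$ lies over the singular set, which does not meet $\Delta$. Hence $S$ fibres over $S^{n+1}$ with fibres of dimension at most $d$. In particular $\dim S>d$, and $TS$ is stably isomorphic to a bundle of rank at most $d$. The normal bundle of $S$ also has rank at most $d$. By Step 1 we get $\langle\mathcal L_S,[S]\rangle=0$.

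\medskip

\textit{Step 3: the main term.} Take the pull-back of $T\OO$ to each half of $E$. Glue the two copies by the bundle map covering $\Phi$ which is $df_s$ over $D^n_-\times\OO$, is $\psi$ over $\Delta$, and is the identity elsewhere. This gives a vector bundle $V$ of rank $d$ on $E$, and $L_k(V)=0$ by Step 1.

Both $TE$ and $\varepsilon^{n+1}\oplus V$ are obtained by gluing two copies of $\varepsilon^{n+1}\oplus T\OO$. Outside $\Delta$ their gluing maps differ by a block triangular automorphism with identity diagonal blocks. Over $\Delta$ they differ by $\beta$. To read off the last statement from Lemma \ref{lemma disc}, one uses the frame of $\R^{n+1}$ given by the radial direction and the coordinates of $D^n_+$. This frame can be deformed to a constant one, and the deformation does not change the class, because $\Phi$ preserves the $S^n$-coordinate on $\partial\Delta$.

Up to homotopy, the two gluing maps thus differ by an automorphism of class $\beta$ supported in $\Delta$. After stabilizing, it can be moved into the trivial summand. It follows that $TE$ is stably isomorphic to $V\oplus\rho^*\kappa$, where $\kappa$ is the bundle over $S^{4k}$ with clutching class $\beta$, and $\rho:E\to S^{4k}$ collapses the complement of a ball in the regular part. Therefore
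$$\langle L_k(TE),[E]\rangle=\pm\,s_k\langle p_k(\kappa),[S^{4k}]\rangle\neq0\,,$$
because $\beta$ has infinite order.

\medskip

The three steps contradict \eqref{eq kawasaki}, and this proves the first assertion. The rational Hurewicz homomorphism of a connected topological group is injective. So $\Diff_0(\OO)$ has non-zero rational homology in infinitely many degrees, and the remaining assertions follow.
\end{proof}

\subsection{Consequences}

\begin{Corollary}\label{cor classifying}
Let $\mathcal G$ be either $\Diff(\OO)$ for a closed orientable orbifold, or $\Diff_\partial(M)$ for a compact orientable manifold, of dimension $d\geq5$. Let $\mathcal G_0$ be its identity component. Then $H^*(B\mathcal G_0;\Q)$ is non-zero in infinitely many degrees, and $B\mathcal G$ is not weakly equivalent to a finite-dimensional complex.
\end{Corollary}

\begin{proof}
The first assertion of Theorem \ref{thm main} holds also for $\Diff_\partial(M)$, as one sees by extending by the identity to the double of $M$. By Morlet's theorem $B\Diff_\partial(D^d)$ is a component of a loop space. Hence its universal cover is rationally a product of Eilenberg--Mac~Lane spaces. For every $r$, Theorem \ref{thm main} then gives a map from a product $K(\Q,n_1)\times\dots\times K(\Q,n_r)$ to the rationalization of $B\mathcal G_0$ which is injective on homotopy groups.

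The mapping theorem of F\'elix and Halperin \cite[Theorem 28.6]{fht} states that, if a map of simply connected spaces is injective on rational homotopy, then the rational Lusternik--Schnirelmann category of the source is at most that of the target. The product has cup length at least $r$. So $B\mathcal G_0$ has infinite rational category, and its rational cohomology cannot be bounded in degree. The last statement follows because $B\mathcal G_0$ is the universal cover of $B\mathcal G$.
\end{proof}

\begin{Corollary}\label{cor spherical}
Let $d\geq3$ and let $G$ be a finite subgroup of $\SO(d+1)$. The inclusion $\Isom(S^d/G)\to\Diff(S^d/G)$ is a homotopy equivalence if and only if $d=3$.
\end{Corollary}

\begin{proof}
The case $d=3$ is due to Chow and Li \cite[Corollary 1.1]{chow-li}, and to Mecchia and Seppi \cite{mecchia-seppi} on $\pi_0$. The case $d\geq5$ is contained in Theorem \ref{thm main}.

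For $d=4$ we use Watanabe's theorem that $\pi_4\Diff_\partial(D^4)\otimes\Q\neq0$ \cite{watanabe}. The extension map $\iota:\Diff_\partial(D^4)\to\Diff(S^4)$ is injective on homotopy groups, by the standard splitting $\Diff(S^4)\simeq\Or(5)\times\Diff_\partial(D^4)$. Choose the disc so that its translates under $G$ are disjoint. The normalizer of $G$ in $\Diff(S^4)$ is a finite covering of $\Diff(S^4/G)$, and the extension map to $\Diff(S^4/G)$ lifts to it as
$$f\longmapsto\prod_{g\in G}g\,\iota(f)\,g^{-1}\,.$$
Since $\SO(5)$ is connected, this map induces $|G|\,\iota_*$ with values in $\pi_4\Diff(S^4)$. Hence $\pi_4\Diff(S^4/G)\otimes\Q\neq0$, whereas a Lie group has no rational homotopy in positive even degrees.
\end{proof}

We end by indicating the limits of the method. Orientability cannot be removed from the argument. A reflection of the disc changes the sign of the Pontryagin invariant of a family (see \cite{kupers-rw}), while in a connected non-orientable manifold a family and its mirror image become homotopic. In dimension four we have neither Morlet's theorem nor an analogue of Theorem \ref{thm rank five}. Whether $\Diff_0(M)$ can have the homotopy type of a Lie group for some closed $4$-manifold, or for some non-orientable manifold of higher dimension, is not decided here.

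\end{document}
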